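# The Caccetta–Häggkvist conjecture up to a vanishing additive error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caccetta and Häggkvist conjectured that every $n$-vertex digraph with minimum out-degree at least $r$ has a directed cycle of length at most $\lceil n/r\rceil$. For large $n/r$, the best general bound has been $n/r+73$ since 2002. We prove the bound $\lceil n/r+(n/r)^{-1/5}\rceil$ whenever $n/r$ exceeds an absolute constant. In this range the conjecture therefore holds exactly unless $n/r$ is an integer or lies just below one, and it always holds to within 1. We also extend the second neighborhood theorem to larger distances and deduce the Behzad–Chartrand–Wall conjecture for girth 5.

## 1. Introduction

Digraphs are finite and nonempty, with no loops or parallel arcs. Paths, walks and cycles are directed.

Seymour's second neighborhood conjecture says that every oriented graph has a vertex with at least as many vertices at distance two as at distance one. Dara, Francis, Jacob and Narayanan [5] proved it for two classes of graphs. It has since been proved in full by OpenAI [11]. Bourneuf, Charbit, Coulomb and Thomassé [2] gave a short proof, and they also announce the two-vertex strengthening conjectured in [5].

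As noted in [5], Seymour's conjecture implies a special case of the following older problem, which is still open.

**Conjecture (Caccetta–Häggkvist [3]).** Every digraph with $n$ vertices and minimum out-degree at least $r\ge1$ has a cycle of length at most $\lceil n/r\rceil$.

The bound is attained by the digraph on $\mathbb Z_n$ with arcs $i\to i+1,\dots,i+r$.

### Previous results

- The conjecture holds for $r\le5$ [3, 7, 9] and for $n\ge 2r^2-3r+1$ (Shen [13]). For a given ratio $n/r$, these results cover only finitely many $r$.
- Chvátal and Szemerédi [4] proved the bound $n/r+2500$. Nishimura [10] lowered the constant to 304, and Shen [14] lowered it to 73. See [8] for a recent account.
- The weaker conjecture in which in-degrees are also at least $r$ follows from the second neighborhood theorem when $\lceil n/r\rceil=3$. It was open for every larger value [6]. Its regular case is the 1970 conjecture of Behzad, Chartrand and Wall [1].

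### New results

**Theorem 1.** There is an absolute constant $k_0$ such that the following holds for every integer $k\ge k_0$. If a digraph with $n$ vertices has minimum out-degree at least $r\ge1$ and no cycle of length at most $k$, then
$$n>(k-k^{-1/5})\,r .$$

The conjecture asserts $n>kr$. Taking $k=\lceil x+x^{-1/5}\rceil$ gives the following.

**Corollary 2.** Let $x=n/r\ge k_0$. Every digraph with $n$ vertices and minimum out-degree at least $r$ has a cycle of length at most
$$\lceil x+x^{-1/5}\rceil\le\lceil n/r\rceil+1 .$$
In particular, the Caccetta–Häggkvist conjecture holds for $(n,r)$ whenever $\lceil x\rceil-x\ge x^{-1/5}$.

The second result needs no largeness assumption. Its case $j=1$ is the second neighborhood theorem.

**Theorem 3.** Let $j\ge1$. Every digraph with no cycle of length at most $2j$ has a vertex $v$ such that at least $(j+1)d^+(v)$ vertices lie at distance between $1$ and $j+1$ from $v$.

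**Corollary 4.** Every $n$-vertex digraph with all in-degrees and out-degrees at least $n/4$ has a cycle of length at most 4. In particular, the Behzad–Chartrand–Wall conjecture holds for girth 5.

We do not prove the full Caccetta–Häggkvist conjecture. When $n/r$ is an integer, Corollary 2 misses it by 1. The constant $k_0$ is effective but very large, and the exponent $1/5$ is not optimized.

Theorem 1 uses one outside result.

**Shen's theorem [14].** A digraph with $n$ vertices and minimum out-degree at least $r\ge1$ has a cycle of length at most $n/r+73$.

Theorem 3 uses the main result of [2], which is stated in Section 7.

## 2. Setup for Theorem 1

In Sections 2–6, $k$ is sufficiently large. The digraph $G$ has $n$ vertices, minimum out-degree at least $r$, and no cycle of length at most $k$. Thus it has no closed walk of length between $1$ and $k$.

We write $d(u,v)$ for the distance from $u$ to $v$. Distances from or to a set are minima over that set. We say that $u$ *reaches* $v$ in $x$ steps if $d(u,v)\le x$. All implied constants are absolute. Put
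$$\varepsilon=k^{-2/9},\quad M=\lfloor k^{1/4}\rfloor,\quad h=\lceil\log_2k\rceil+1,\quad \theta=\lfloor k/10\rfloor,\quad \alpha=\frac{26r}{k},\quad A=\frac{65Mr}{k}.$$

We shall prove
$$n\ge kr-O(\varepsilon r).\tag{1}$$
This suffices because $\varepsilon=o(k^{-1/5})$. We may assume $n\le kr$. We may also assume $r\ge k$, by replacing each vertex with $k$ independent copies.

**Outline.** We try to find $k$ disjoint consecutive layers of about $r$ vertices each. We grow breadth-first layers and restart after every $M$ to $4M$ layers, discarding a few vertices. A potential function keeps the layers close to size $r$, and this makes restarts cheap.

A layer can fall short of $r$ by some $a=O(r/k)$. This happens in the iterated blow-up of a $(k+1)$-cycle. Over $k$ layers the loss can be $ka$, which is of order $r$ and would give only a constant additive error. The main point is that a layer short by $a$ is preceded by about $ka$ vertices that can be counted *in addition to* the next $k$ layers. Starting at an almost worst layer therefore cancels the loss.

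We begin with a standard ball-growing estimate.

**Lemma 5.** Let $U$ be a nonempty set of vertices.

(a) Some vertex of $U$ has at most $2|U|/k$ out-neighbors in $U$.

(b) Let $\emptyset\ne W_0\subseteq U$, and let $W_i$ be the set of vertices reached from $W_0$ in $i$ steps in $G[U]$. For every integer $N\ge1$, some vertex of $W_{N-1}$ has at most $(1/N+2/k)|W_N|$ out-neighbors in $U$.

*Proof.* For (a), apply Shen's theorem to $G[U]$. For (b), choose $i<N$ with $|W_{i+1}\setminus W_i|\le|W_N|/N$ and apply (a) to $W_i$. ∎

## 3. States and their layers

A *state* is a pair $(B,T)$ of vertex sets such that $1\le|T|\le2r$, $|B|\le2hr$, and
$$d(T,u)>4M\quad\text{and}\quad d(u,T)\le5M\qquad\text{for all }u\in B .$$
Think of $T$ as the current layer and $B$ as the few layers just behind it.

Put $\eta(u)=k$ for $u\in B$, and $\eta(u)=\min\{k,d(T,u)\}$ otherwise. The *potential* of the state is
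$$\Phi(B,T)=k|T|+\sum_u\eta(u).$$
Let $\Psi(T)=\sum_u\min\{k,d(T,u)\}$ and $\Psi^*=\max_v\Psi(\{v\})$. The *defect* of the state is $(\Psi^*-\Phi(B,T))/(kr)$, which may be negative. The state is *admissible* if its defect is at most $k^{0.23}$.

For a given state, define
$$L_j=\{u:d(T,u)=j\},\qquad S_j=L_0\cup\dots\cup L_j .$$
For $j\ge1$, define
$$e_j=\max\{0,|L_j|-r\},\qquad a_j=\max\{0,r-|L_j|\},\qquad Y_j=\{u\in L_j:d(u,S_{j-1})\le\theta\}.$$
Finally, put $e_0=0$ and $E_m=e_1+\dots+e_m$.

**Lemma 6.** An admissible state satisfies $E_{4M}=O(k^{0.24}r)$. Consequently $|S_m|\le1.01mr$ for $M\le m\le4M$, and in particular $|S_{4M}|\le5Mr$.

*Proof.* Put $R=4M$, $q=|S_R|$, $\lambda(u)=d(T,u)$ and $H=2k^{0.23}$. Since $\Psi(T)\ge\Phi(B,T)-k|T|-k|B|$, we have $\Psi^*-\Psi(T)\le Hkr$.

For $y\in S_R$ and any $u$, the triangle inequality gives
$$\min\{k,d(y,u)\}-\min\{k,\lambda(u)\}+\lambda(y)\ge0 .$$
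Summing over $u$ and dropping the terms outside $S_R$, we get
$$Hkr+n\lambda(y)\ge\sum_{u\in S_R}\bigl(\min\{k,d(y,u)\}-\lambda(u)+\lambda(y)\bigr).$$
Now sum over $y\in S_R$. The $\lambda$ terms on the right cancel, and $d(y,u)+d(u,y)>k$ for $y\ne u$. Using $n\le kr$, we obtain
$$\frac{q(q-1)}2\le r\Bigl(Hq+\sum_{y\in S_R}\lambda(y)\Bigr).$$

Lemma 5(b) with $U=V(G)$ gives $|S_j|\ge jr/(1+2j/k)\ge(j-1)r$ for $j\le R$. Hence
$$\sum_{y\in S_R}\lambda(y)=\sum_{j=0}^{R-1}(q-|S_j|)\le Rq-\frac{r(R^2-3R)}2 .$$
With $x=q/r$, the last two displays give $(x-R)^2\le(2H+1)x+3R$. Since $H=o(R)$, it follows that
$$x\le R+O(\sqrt{HR})=R+O(k^{0.24}).$$
By Lemma 5(a), $a_j\le2q/k$ for $j\le R$. Thus $E_R\le q-Rr+2Rq/k=O(k^{0.24}r)$.

The remaining claims follow from $|S_m|\le(m+2)r+E_m$. ∎

The next lemma says that few vertices of a thin layer can return quickly to an earlier layer.

**Lemma 7.** For an admissible state and $1\le j\le4M$, we have $a_j\le A$. If $e_{j-1}\le r/4$, then
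$$a_j\le\alpha\qquad\text{and}\qquad|Y_j|\le2(e_j+\alpha).$$
In all cases $a_j\le\alpha+e_{j-1}/10$.

*Proof.* Let $P(j,x)$ be the statement that every vertex of $S_{j-1}$ reaches at least $r-x$ vertices of $L_j$ in $3\theta$ steps.

We first show that $P(j,x)$ implies $a_j\le x$ and $|Y_j|\le2(e_j+x)$. The first inequality is clear. For the second, each $y\in Y_j$ has walks through $S_{j-1}$, of positive length at most $4\theta$, to all but at most $e_j+x$ vertices of $L_j$. Since $8\theta\le k$, no such walk is closed, and no two vertices are joined by such walks in both directions. Hence $|Y_j|(|Y_j|-e_j-x)\le|Y_j|^2/2$, as required.

For $u\in S_{j-1}$, apply Lemma 5(b) with $U=S_{j-1}$, $W_0=\{u\}$ and $N=\theta$. It shows that
$$u\text{ reaches at least }r-13|W_\theta|/k\text{ vertices of }L_j\text{ in }\theta\text{ steps}.\tag{2}$$
As $|W_\theta|\le5Mr$, this proves $P(j,A)$. As $|S_0|\le2r$, it also proves $P(1,\alpha)$.

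Now let $j\ge2$ and $e_{j-1}\le r/4$. Then $|Y_{j-1}|\le r/2+2A<r-A$. Every vertex of $S_{j-1}$ either lies in $L_{j-1}\setminus Y_{j-1}$ or reaches $S_{j-2}$ in $\theta$ steps. By (2) at level $j-1$, in both cases it reaches some $u\in L_{j-1}\setminus Y_{j-1}$ in $2\theta$ steps. For this $u$, the set $W_\theta$ in (2) at level $j$ lies in $L_{j-1}$, so it has at most $2r$ vertices. This proves $P(j,\alpha)$.

The last claim follows because $A\le r/40$. ∎

## 4. Passing to a new state

Fix an admissible state. For integers $1\le i<m\le4M$ and a real number $s$, call $(i,m,s)$ *quiet* if
$$b:=3(e_{i-1}+\dots+e_m)+3(m-i)\alpha\qquad\text{satisfies}\qquad3b\le s\le r/1000 .$$
In that case Lemma 7 gives, for $i\le j\le m$,
$$|L_j|\le r+b,\qquad|Y_j|\le b,\qquad|L_j\setminus Y_j|\ge r-b .\tag{3}$$
It also shows that the numbers $\beta_j=2|L_j|/k+|Y_j|+e_{j+1}$ satisfy
$$\beta_i+\dots+\beta_{m-1}\le b.\tag{4}$$

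Let $T(m,s)$ be the set of vertices in $L_m\setminus Y_m$ with at least $s$ in-neighbors in $L_{m-1}$. Note that all out-neighbors of a vertex of $L_j\setminus Y_j$ lie in $L_j\cup L_{j+1}$.

**Lemma 8.** Let $(i,m,s)$ be quiet.

(a) $|L_m\setminus T(m,s)|\le5s$.

(b) Fix $t\in T(m,s)$. Let $z(j,c)$ count the vertices $u\in L_j$ with $d(u,t)\le m-j+c$, so that $z(j,-1)=0$. Call $(j,c)$ *full* if every vertex of $L_j\setminus Y_j$ is counted. Let $i\le j<m$ and $c\ge0$. If $(j,c)$ is full, then $z(j,c)\ge r-b$. Otherwise
$$z(j,c)\ge z(j+1,c)+z(j,c-1)-\beta_j.\tag{5}$$
Moreover, $z(j,0)\ge s-b$ for all $i\le j<m$.

*Proof.* (a) Let $C$ be the set of vertices of $L_m$ with fewer than $s$ in-neighbors in $L_{m-1}$. We claim $|C|\le2b+4s$, and we may suppose $C\ne\emptyset$.

At most $2s$ vertices of $L_{m-1}$ have $|C|/2$ or more out-neighbors in $C$. Remove them and $Y_{m-1}$ from $L_{m-1}$. The remainder is nonempty by (3). Apply Lemma 5(a) to it and count the out-neighbors of the resulting vertex:
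$$r\le2|L_{m-1}|/k+|Y_{m-1}|+2s+|L_m|-|C|/2 .$$
So $|C|\le2\beta_{m-1}+4s\le 2b+4s$. Therefore $|C|+|Y_m|\le3b+4s\le5s$.

(b) The full case follows from (3). Otherwise, let $W$ be the nonempty set of vertices of $L_j\setminus Y_j$ not counted by $z(j,c)$. Choose $v\in W$ with at most $2|L_j|/k$ out-neighbors in $W$. No out-neighbor of $v$ is counted by $z(j,c-1)$ or by $z(j+1,c)$. Hence
$$r\le2|L_j|/k+|Y_j|+\bigl(z(j,c)-z(j,c-1)\bigr)+\bigl(|L_{j+1}|-z(j+1,c)\bigr),$$
which gives (5).

Finally, $z(m-1,0)\ge s$ and $r-b\ge s$. Downward induction gives $z(j,0)\ge s-(\beta_j+\dots+\beta_{m-2})\ge s-b$. ∎

**Lemma 9 (a step).** Let $(B,T)$ be admissible, let $M\le m\le4M$, and let $(m-h,m,s)$ be quiet. Put
$$T'=T(m,s),\qquad B'=L_{m-h}\cup\dots\cup L_{m-1},\qquad Q=S_{m-1},\qquad\gamma=|Q|+|T'|-|T|-mr .$$
Then $(B',T')$ is a state, and the following hold.

(a) Every $u\in Q$ satisfies $d(T',u)>\theta$ and $d(u,T')\le1.03m$. If $u\in L_j\setminus Y_j$ with $1\le j<m$, then $d(u,T')\le1+|Q\setminus S_{j-1}|/(0.99r)$.

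(b) $d(u,t)\le1.03m$ for all $u\in T$ and all $t\in T'$.

(c) $\gamma\ge E_m-(a_1+\dots+a_m)-5s$.

(d) $\Phi(B',T')-\Phi(B,T)\ge k\gamma-O(hMr+M^2E_m)$.

We call $m$ the *length* of the step, $Q$ its *region*, and $\gamma$ its *gain*.

*Proof.* (a) The first inequality holds because $T'\cap Y_m=\emptyset$.

Let $u\in Q$ and let $N$ be an integer with $1\le N<d(u,T')$. Apply Lemma 5(b) with $U=Q$ and $W_0=\{u\}$. No vertex of $W_{N-1}$ has an out-neighbor in $T'$, so each has at least $r-5s\ge0.995r$ out-neighbors in $Q$. Thus $N\le|W_N|/(0.99r)$. By Lemma 6,
$$d(u,T')\le1+|Q|/(0.99r)\le1.03m .$$
In particular $N\le\theta$. So if $u\in L_j\setminus Y_j$, then $W_N\subseteq Q\setminus S_{j-1}$, which gives the last inequality.

Together with (3) and Lemma 8(a), this shows that $(B',T')$ is a state.

(b) Fix $t\in T'$. We claim that, for $0\le l\le h-1$ and $c\ge0$,
$$z(m-1-l,c)\ge\min\Bigl\{r-b,\ b+\tbinom{l+c}{c}b\Bigr\}.$$
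If $l=0$ or $c=0$, the left side is at least $s-b\ge2b$. The other cases follow by induction from Lemma 8(b), Pascal's rule and $\beta_j\le b$.

Take $l=c=h-1$. Then $\binom{l+c}{c}\ge2^{h-1}\ge k$ and $b\ge r/k$, so $z(m-h,h-1)\ge r-b$. By (3),
$$\text{at most }2b\text{ vertices }u\in L_{m-h}\text{ have }d(u,t)\ge2h.\tag{6}$$

Put $Q^-=S_{m-h-1}$, $q=|Q^-|$ and $r'=r-A-2b\ge0.99r$. Define
$$D(u)=\max_{t\in T'}d(u,t),\qquad U_l=\{u\in Q^-:D(u)>l\}.$$
Suppose $l\ge2h$ and $U_l\ne\emptyset$. By Lemma 5(a), some $v\in U_l$ has at most $A$ out-neighbors in $U_l$. Choose $t\in T'$ with $d(v,t)>l$. Every out-neighbor of $v$ lies in $U_{l-1}$ or is one of the vertices in (6). Hence $|U_{l-1}\setminus U_l|\ge r'$.

It follows that $|U_{2h-1+l}|\le\max\{0,q-lr'\}$ for all $l\ge0$. Therefore
$$D(u)\le2h+q/r'\le1.03m\quad(u\in Q^-),\qquad\sum_{u\in Q^-}D(u)\le2hq+\frac{q^2}{2r'}.\tag{7}$$
Since $T\subseteq Q^-$, this proves (b).

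(c) We have $\gamma=\sum_{j=1}^m(|L_j|-r)-|L_m\setminus T'|$. Apply Lemma 8(a).

(d) Each of $L_1,\dots,L_m$ has at least $r'$ vertices, so $\sum_{u\in Q^-}d(T,u)\le q+q^2/(2r')$. With (7), this gives
$$\Delta:=\sum_{u\in Q^-}\bigl(d(T,u)+D(u)-m\bigr)\le q\,(2h+1+q/r'-m).$$
Since $q\le mr+E_m$ and $b\le3E_m+3h\alpha$,
$$q/r'-m\le\frac{m(A+2b)+E_m}{r'}=O(1+ME_m/r).$$
Thus $\Delta\le O(hMr+M^2E_m)$.

Let $\eta'$ be the function associated with $(B',T')$, and put $f(u)=\eta'(u)-\eta(u)+m$. The sets $B$, $B'$, $Q^-$ and $T'$ are pairwise disjoint.

- For $u\in B'$, we have $f(u)=k-d(T,u)+m\ge k$.
- For $u\in Q^-$, the absence of short cycles gives $\eta'(u)\ge k-D(u)$. So $f(u)\ge k-(d(T,u)+D(u)-m)$.
- For $u\in B$, the definition of a state and (b) give $D(u)\le10M$. So $f(u)\ge-10M$.
- For every other $u$, we have $f(u)\ge0$ because $T'\subseteq L_m$.

Hence $\sum_uf(u)\ge k|Q|-\Delta-10M|B|$. On the other hand,
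$$\Phi(B',T')-\Phi(B,T)=k(|T'|-|T|)+\sum_uf(u)-mn .$$
Since $n\le kr$ and $|B|\le2hr$, part (d) follows. ∎

Call an admissible state *clean* if $E_{3M}\le r/\sqrt k$. The *shortfall* of a clean state is $a=\max_{1\le j\le2M}a_j$. By Lemma 7, $0\le a\le\alpha$.

**Lemma 10 (ordinary steps).** From every admissible state there is a step with the following properties.

(a) If the state is not clean, the gain is nonnegative and the potential strictly increases.

(b) If the state is clean with shortfall $a$, the gain is at least $-ma-O(hr/k)$ and the defect increases by at most $O(hM/k)$.

*Proof.* Let $I=[M,2M]$ if the state is clean, and $I=[3M,4M]$ otherwise. We claim that some $m\in I$ satisfies
$$e:=e_{m-h-1}+\dots+e_m\le\min\{10^{-5}r,\ E_m/100+r/k\}.$$
The interval $I$ contains $\lfloor M/(h+2)\rfloor$ disjoint blocks of $h+2$ consecutive indices. By Lemma 6, only $O(k^{0.24})$ of them violate the first bound. A block ending at $m$ that violates the second bound has $E_m>r/k$ and $E_{m-h-2}<0.99E_m$. By Lemma 6 again, there are $O(\log k)$ such blocks. Since $k^{0.24}=o(M/h)$, some block satisfies both bounds.

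Take $s=9(e+h\alpha)$. Then $(m-h,m,s)$ is quiet, and Lemma 9(c) gives
$$\gamma\ge0.55E_m-(a_1+\dots+a_m)-O(hr/k).$$
This proves the bound on the gain in (b).

By Lemma 7, $a_1+\dots+a_m\le m\alpha+E_m/10$. Using Lemma 9(d) and $M^2=o(k)$, we get
$$\gamma\ge0.45E_m-O(Mr/k),\qquad\Phi(B',T')-\Phi(B,T)\ge0.4kE_m-O(hMr).$$
The second inequality completes (b). If the state is not clean, then $E_m\ge E_{3M}>r/\sqrt k$, so both right-hand sides are positive. This proves (a). ∎

## 5. A short layer supplies extra vertices

The term $ka$ in the next lemma will pay for the shortfalls of $k$ subsequent layers.

**Lemma 11 (the special step).** Let $(B,T)$ be clean with shortfall $a$. There is a step of length $3M$, to a state $(B',T')$, that increases the defect by at most $O(1)$. For this step there are an integer $0\le p<2M$ and a set $X\subseteq Q$ such that
$$|X|+|T'|\ge(3M-p)r+ka-O(\varepsilon r),$$
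and every $u\in X$ satisfies at least one of the following:

(i) $d(u,t)\le3M-p$ for all $t\in T'$;

(ii) $d(u,T')\le M/2$.

*Proof.* Take $m=3M$ and $s=\varepsilon r$. Both $(m-h,m,s)$ and $(1,m,s)$ are quiet. Lemma 9 gives a step with gain at least $-O(\varepsilon r)$, and hence the bound on the defect. From now on $b$ refers to $(1,m,s)$, so $b=O(r/\sqrt k)=o(s)$.

Choose $0\le p<2M$ with $a_{p+1}=a$.

**Claim 1.** Every $u\in L_j\setminus Y_j$ with $p<j<m$ satisfies (i) or (ii).

If $j>m-M/4$, then (ii) follows from Lemma 9(a) and cleanness.

For the other levels, fix $t\in T'$. If $(j,1)$ is not full, Lemma 8(b) gives
$$z(j,1)\ge z(j+1,1)+s-2b\ge z(j+1,1)+s/2.\tag{8}$$
All these counts are at most $2r$. So $(j,1)$ is full for some $j$ with $m-O(1/\varepsilon)\le j<m$.

If $(j+1,1)$ is full, then so is $(j,1)$. Otherwise (8) would give $z(j,1)\ge r-b+s/2>|L_j|$. Since $1/\varepsilon=o(M)$, the pair $(j,1)$ is therefore full for all $1\le j\le m-M/4$.

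For $p<j\le m-M/4$, it follows that $d(u,t)\le m-j+1\le m-p$. As $t$ was arbitrary, this is (i).

**Claim 2.** Some $Z\subseteq S_p$ has $|Z|\ge ka-O(\varepsilon r)$, and all its vertices satisfy (i).

If $a=0$, take $Z=\emptyset$. Otherwise $|L_{p+1}|=r-a$, so $G[S_p]$ has minimum out-degree at least $a$. Let $Z$ be the set of vertices of $S_p$ with at most $\varepsilon r/2$ out-neighbors in $S_p$.

A vertex of $Z$ has arcs to all but at most $\varepsilon r/2$ vertices of $L_{p+1}$. For each $t\in T'$, Lemma 8(b) gives $z(p+1,0)\ge s-b>\varepsilon r/2$. So every vertex of $Z$ has an out-neighbor counted by $z(p+1,0)$, and hence satisfies (i).

To bound $|Z|$, put
$$N_1=\lceil30M/\varepsilon\rceil,\qquad N=\lfloor\varepsilon k/104\rfloor .$$
Then $Na\le\varepsilon r/4$.

For $u\in S_p\setminus Z$, apply Lemma 5(b) with $U=S_p\setminus Z$ and $W_0=\{u\}$. It shows that $u$ reaches, in $N_1-1$ steps, a vertex of $U$ with at most
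$$5Mr(1/N_1+2/k)\le\varepsilon r/4$$
out-neighbors in $U$. That vertex has more than $\varepsilon r/4$ out-neighbors in $Z$. Thus $u$ reaches at least $Na$ vertices of $Z$ in $N_1$ steps. In particular $Z\ne\emptyset$.

Now let $v\in Z$, and consider its out-ball of radius $N$ in $G[S_p]$. If this ball leaves $Z$, then $v$ reaches at least $Na$ vertices of $Z$ in $N+N_1$ steps. Otherwise, by Lemma 5(b), the ball contains at least $Na/(1+2N/k)$ vertices of $Z$.

Form a digraph on $Z$ with an arc $v\to v'$ whenever $1\le d(v,v')\le N+N_1$. Its minimum out-degree is at least $Na/(1+2N/k)-1$. All its cycles are longer than $k/(N+N_1)$. Shen's theorem gives
$$|Z|\ge\Bigl(\frac{k}{N+N_1}-73\Bigr)\Bigl(\frac{Na}{1+2N/k}-1\Bigr).$$
Here $N/k=O(\varepsilon)$ and $N_1/N=O(k^{-11/36})=O(\varepsilon)$. Since $ka\le26r$ and $r\ge k$, the right side is at least $ka-O(\varepsilon r)$. This proves Claim 2.

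Take
$$X=Z\cup\bigcup_{p<j<m}(L_j\setminus Y_j).$$
By (4) and Lemmas 7 and 8(a),
$$|X|+|T'|\ge|Z|+(m-p)(r-\alpha)-b-5s\ge(m-p)r+ka-O(\varepsilon r).\qquad∎$$

## 6. Proof of Theorem 1

**Choosing the start.** By Lemmas 10 and 11, there is an absolute constant $C_0>0$ with the following property. One special step followed by at most $k/M+1$ ordinary steps, all taken from admissible states, increases the defect by at most $C_0h$.

Some clean state has defect at most 0. To find one, start from $(\emptyset,\{v\})$ with $\Psi(\{v\})=\Psi^*$, and take ordinary steps while the state is not clean. The potential strictly increases, so all these states are admissible and the process ends.

Among all clean states, choose $(B_0,T_0)$, with shortfall $a$ and defect $\delta$, to maximize
$$\frac{ka}{\varepsilon r}-\frac{\delta}{C_0h}.$$
The maximum is nonnegative and $a\le\alpha$, so $\delta\le26C_0h/\varepsilon$.

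Apply Lemma 11 to obtain $p$, $X$ and a state $(B_1,T_1)$. Put $\tau_1=3M$. Then take ordinary steps. Let the step from $(B_i,T_i)$ have length $m_i$, region $Q_i$ and gain $\gamma_i$, and put $\tau_{i+1}=\tau_i+m_i$. Stop at the index $N$ for which
$$\tau_N\le p+k<\tau_{N+1}.$$
By induction, every state encountered has defect at most $\delta+C_0h=O(k^{2/9}\log k)$. So it is admissible, and the construction can continue.

By the choice of $(B_0,T_0)$, every clean state encountered has shortfall at most $a+\varepsilon r/k$. Since $m_1+\dots+m_{N-1}\le k$, Lemma 10 gives
$$\sum_{i=1}^{N-1}\gamma_i\ge-ka-\varepsilon r-O(hr/M)\ge-ka-O(\varepsilon r).\tag{9}$$

Truncate the last region to
$$Q_N^*=\{u:d(T_N,u)\le p+k-\tau_N\},$$
and put $Q_i^*=Q_i$ for $1\le i<N$.

**The sets $X,Q_1^*,\dots,Q_N^*$ are pairwise disjoint.** Consecutive sets in this list are disjoint by the first inequality of Lemma 9(a).

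Every vertex of $T_{i+1}$ is at distance $m_i$ from $T_i$. So every vertex of $Q_i^*\cup\dots\cup Q_N^*$ is at distance at most $p+k-\tau_i$ from $T_i$. As $G$ has no short closed walk, we obtain:

> $(*)$ If $u$ has a walk of positive length at most $\tau_i-p$ to every vertex of $T_i$, then $u\notin Q_i^*\cup\dots\cup Q_N^*$.

Recall that $\tau_i-p>M$ for all $i\ge1$.

- A vertex of $X$ satisfying (i) of Lemma 11 meets the hypothesis of $(*)$ at index 1.
- A vertex of $X$ satisfying (ii) has, by Lemma 9(b), a walk through $T_1$ to every vertex of $T_2$ of length at most
$$M/2+1.03m_1\le m_1+M\le\tau_2-p .$$
So $(*)$ applies at index 2.
- For $1\le i\le N-2$, a vertex of $Q_i$ has, by Lemma 9(a) and (b), a walk through $T_{i+1}$ to every vertex of $T_{i+2}$ of length at most
$$1.03(m_i+m_{i+1})\le m_i+m_{i+1}+M\le\tau_{i+2}-p .$$
So $(*)$ applies at index $i+2$.

This proves disjointness.

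**Counting.** By the definition of the gain,
$$|Q_i|=m_ir+\gamma_i+|T_i|-|T_{i+1}|.$$
By Lemma 7,
$$|Q_N^*|\ge|T_N|+(p+k-\tau_N)r-4MA,$$
and $MA=O(r/\sqrt k)$. Adding the sizes of the disjoint sets, and then using Lemma 11 and (9), we get
$$\begin{aligned}
n&\ge|X|+|T_1|+(p+k-3M)r+\sum_{i=1}^{N-1}\gamma_i-O(\varepsilon r)\\
&\ge(3M-p)r+ka+(p+k-3M)r-ka-O(\varepsilon r)\\
&=kr-O(\varepsilon r).
\end{aligned}$$
This is (1), and Theorem 1 follows. ∎

## 7. Proof of Theorem 3

This section is independent of Sections 2–6. We first state the result of [2] that we use.

Call a family $(H_v)_{v\in V}$ of subsets of $V$ *oriented* if $v\in H_v$ for all $v$, and no distinct $u,v$ satisfy both $u\in H_v$ and $v\in H_u$.

Let $K$ be an oriented graph on $V$, and write $N_K^\pm[\cdot]$ for closed neighborhoods. An *extension* of $K$ is an oriented family with $H_v\supseteq N_K^+[v]$ for all $v$. For any family $H$, put
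$$\Gamma_K(H)=\sum_v|N_K^+[H_v]\setminus H_v| .$$
An extension $H$ is *saturated* if $\Gamma_K(H')\ge\Gamma_K(H)$ for every extension $H'$ with $H'_v\supseteq H_v$ for all $v$.

**Residual theorem ([2, Theorem 1 and Section 1]).** Let $H$ be a saturated extension of $K$, and put $R_v=\bigcap_{u\in N_K^-[v]}H_u$. Then $(N_K^+[R_v])_v$ is an extension of $K$, and $\Gamma_K(R)\le\Gamma_K(H)$.

Put $J=j+1$. Suppose Theorem 3 fails. Choose a counterexample $G$ with the fewest vertices and, subject to that, the fewest arcs. It has no sink. A terminal strong component is also a counterexample, so $G$ is strongly connected.

Write $F^iS$ for the set of vertices at distance at most $i$ from $S$, and put $\partial S=F^1S\setminus S$.

**Step 1: every nonempty proper vertex set $S$ satisfies**
$$|F^JS\setminus S|<J|\partial S|.\tag{10}$$

We adapt Seacrest's arc-deletion argument [12], which also underlies [11]. For $T\subseteq\partial S$, let $\rho(T)$ be the set of vertices at distance at most $j$ from $T$ in $G-S$. Then $\rho(\partial S)=F^JS\setminus S$.

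Given $T\subsetneq\partial S$, delete all arcs from $S$ to $\partial S\setminus T$. By minimality, the new digraph has a vertex $v$ as in Theorem 3. Let $C\subseteq\partial S\setminus T$ be the set of out-neighbors that $v$ has lost.

Since $v$ fails the conclusion in $G$, its ball of radius $J$ has lost fewer than $J|C|$ vertices. In particular $C\ne\emptyset$ and $v\in S$. In the new digraph every arc leaving $S$ ends in $T$, so the ball has lost all of $\rho(C)\setminus\rho(T)$. Hence
$$|\rho(T\cup C)|-|\rho(T)|<J|C| .$$
Starting from $T=\emptyset$ and repeating until $T=\partial S$ proves (10).

**Step 2: a family that violates (10).**

For a family $P=(P_v)$, put $F^iP=(F^iP_v)$ and
$$\Gamma_i(P)=\sum_v|F^iP_v\setminus P_v| .$$
For $0\le i\le j$, let $\mathcal P_i$ consist of the families $P$ such that $P_v\supseteq F^{j-i}\{v\}$ for all $v$ and $F^iP$ is oriented. This class contains $(F^{j-i}\{v\})_v$, because $G$ has no cycle of length at most $2j$. Let
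$$\mu_i=\min_{P\in\mathcal P_i}\Gamma_i(P),$$
so that $\mu_0=0$.

We claim that
$$\Gamma_i(H)\ge\mu_i\qquad\text{for all }H\in\mathcal P_0\text{ and }1\le i\le j.\tag{11}$$
It suffices to treat an $H\in\mathcal P_0$ minimizing $\Gamma_i$. Let $K$ be the oriented graph with an arc $u\to v$ whenever $1\le d(u,v)\le i$. Then $\Gamma_K=\Gamma_i$. Every extension of $K$ containing $H$ lies in $\mathcal P_0$, so $H$ is a saturated extension of $K$.

If $d(u,v)\le i$, then $H_u\supseteq F^j\{u\}\supseteq F^{j-i}\{v\}$. Hence $R_v\supseteq F^{j-i}\{v\}$. By the residual theorem, $R\in\mathcal P_i$ and $\mu_i\le\Gamma_i(R)\le\Gamma_i(H)$. This proves (11).

Choose $i\in\{1,\dots,j\}$ minimizing $c=\mu_i-\mu_{i-1}$. Then $\mu_l\ge lc$ for all $0\le l\le j$. Let $P\in\mathcal P_i$ attain $\mu_i$. Since $F^1P\in\mathcal P_{i-1}$,
$$\Gamma_1(P)=\mu_i-\Gamma_{i-1}(F^1P)\le c .$$
Since $F^iP\in\mathcal P_0$ and $1\le J-i\le j$, inequality (11) gives
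$$\Gamma_J(P)=\mu_i+\Gamma_{J-i}(F^iP)\ge\mu_i+\mu_{J-i}\ge Jc\ge J\,\Gamma_1(P).$$

However, each $P_v$ contains $v$. It omits the in-neighbors of $v$, because $F^iP$ is oriented. So each $P_v$ is nonempty and proper. Summing (10) over $v$ gives $\Gamma_J(P)<J\,\Gamma_1(P)$, a contradiction. ∎

*Proof of Corollary 4.* Suppose there is no cycle of length at most 4, and take $v$ from Theorem 3 with $j=2$. No vertex at distance at most 3 from $v$ is an in-neighbor of $v$. Hence $n\ge1+3d^+(v)+d^-(v)\ge n+1$, a contradiction. ∎

## References

[1] M. Behzad, G. Chartrand and C. E. Wall, On minimal regular digraphs with given girth, *Fund. Math.* 69 (1970).

[2] R. Bourneuf, P. Charbit, S. Coulomb and S. Thomassé, A short proof of Seymour's Second Neighborhood Conjecture, arXiv:2611.32872.

[3] L. Caccetta and R. Häggkvist, On minimal digraphs with given girth, *Congr. Numer.* 21 (1978), 181–187.

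[4] V. Chvátal and E. Szemerédi, Short cycles in directed graphs, *J. Combin. Theory Ser. B* 35 (1983).

[5] S. Dara, M. C. Francis, D. Jacob and N. Narayanan, Extending some results on the second neighborhood conjecture, arXiv preprint (2018); published in *Discrete Appl. Math.*

[6] A. Grzesik, J. Jaworska and P. Kuc, Minimum outdegree forcing directed cycles, arXiv:2611.22909.

[7] Y. O. Hamidoune, A note on minimal directed graphs with given girth, *J. Combin. Theory Ser. B* 43 (1987).

[8] Y. Hao, H. Lei, J. Liu and Z. Xu, A uniform additive bound on rainbow girth in Aharoni's conjecture, arXiv:2611.39670.

[9] C. T. Hoàng and B. Reed, A note on short cycles in digraphs, *Discrete Math.* 66 (1987).

[10] T. Nishimura, Short cycles in digraphs, *Discrete Math.* 72 (1988).

[11] OpenAI, A proof of Seymour's second-neighborhood conjecture, preprint (2026), github.com/openai/math.

[12] T. Seacrest, Seymour's second neighborhood conjecture for subsets of vertices, preprint (2018).

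[13] J. Shen, On the girth of digraphs, *Discrete Math.* 211 (2000).

[14] J. Shen, On the Caccetta–Häggkvist conjecture, *Graphs Combin.* 18 (2002), 645–654.
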